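\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}{Assumption}[section]
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}
\newcommand{\caA}{\mathcal A}
\newcommand{\caH}{\mathcal H}
\newcommand{\caL}{\mathcal L}
\newcommand{\caR}{\mathcal R}
\newcommand{\caV}{\mathcal V}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Finiteness of anyons and of topological degeneracy]{Finiteness of anyon types and of topological degeneracy from the spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two-dimensional quantum spin systems with a finite range interaction and a spectral gap. We prove that a gapped ground state on the infinite plane has finitely many superselection sectors, with a bound that depends only on the on-site dimension, the range and strength of the interaction, and the gap. Translation invariance, Haag duality and an area law are not assumed. We also prove that the number of locally indistinguishable ground states on a torus obeys the Bravyi--Poulin--Terhal bound, for frustrated and non-commuting interactions and without logarithmic corrections. Both results follow from a decoupling estimate for regions that nearly touch at finitely many points. The proof also gives the area law in infinite volume and the split property for separated cones.
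\end{abstract}

\maketitle

\section{Introduction}

In natural units, the Hall conductance $\kappa$ of a two-dimensional insulator at low temperature is measured to be a fraction, $2\pi\kappa=q/p$. The accepted explanation of the denominator is topological. On a torus, a quantum Hall fluid has several ground states that no local measurement can tell apart, and $p$ may be taken to be their number \cite{WN}. In the plane, the fluid carries anyons \cite{Laughlin,ASW}, and $p$ is controlled by the number of their types. That these two numbers are finite, and do not grow with the sample, is a postulate of the theory of topological order \cite{Kitaev}.

The mathematical theory has inherited this postulate. Hastings and Michalakis \cite{HM}, and later Bachmann, Bols, De Roeck and Fraas \cite{BBDF}, work on a torus with a prescribed number of ground states. In the plane, anyons are described by superselection sectors \cite{Naa11}, which form a braided $C^*$-tensor category if approximate Haag duality holds \cite{Ogata}. Bachmann, Corbelli, Fraas and Ogata \cite{BCFO} found an object of this category whose braiding is determined by $\kappa$. They concluded that $2\pi\kappa$ is rational, provided that the category has finitely many simple objects. Drouot \cite{Drouot} reaches the same conclusion from a different finiteness hypothesis.

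Finiteness is known in solvable models, and under additional structural hypotheses. Naaijkens \cite{Naa13} bounds the number of sectors by the index of a subfactor, whose finiteness then has to be checked. The entanglement bootstrap of Shi, Kato and Kim \cite{SKK} starts from exact entropic identities. On the torus, Bravyi, Poulin and Terhal \cite{BPT} bound the degeneracy of commuting projector Hamiltonians. Their argument has been extended to states with prescribed entropies \cite{Kim} and, up to logarithms, to codes that are assumed to have local recovery maps \cite{FHKK}.

In this article we derive both finiteness statements from the spectral gap. The common input is that two regions of a gapped ground state are almost uncorrelated, in the sense of mutual information, even if they approach each other like two cones at finitely many points. The distance needed at these points does not depend on the size of the regions. An anyon string can therefore be squeezed through a neck with a bounded number of spins, and the dimension of the neck limits the number of anyons.

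The closest result of this kind is the recent proof by OpenAI \cite{OpenAI} of the area law for unique gapped ground states on finite planar domains. It does not apply directly to our setting, since a Hall state has gapless edge modes on such domains and is degenerate on the torus. Moreover, the collars across which it bounds the mutual information widen with the size of the region. We take from \cite{OpenAI} a first entropy bound below the volume, which we reprove in Appendix~\ref{app:subvolume}, and the positive form of the Hamiltonian in Lemma~\ref{lem:positive}. We also take the idea of moving a region to an auxiliary system, and the plan of first improving an entropy exponent and then amplifying.

The central step of \cite{OpenAI} is an interpolation of operators on many replicas. We replace it by a different and much shorter argument. Let $K$ be a sum of positive local terms. Lieb--Robinson bounds control $e^{-tK}$ across a collar of width $w$ only for $t\lesssim w$. We write $e^{-tK}$ as the mean value, over a circle, of evolutions with complex coupling constants. Each of them is a contraction whose couplings vanish along two fronts that move slowly apart, and signals cannot catch up with these fronts. This gives control up to $t\approx w^2$. Since $w^2$ is the scale of the volume, any power saving on the volume law is enough to start a bootstrap. Interpolation over many cuts, and the choice of a cut crossed by few terms, go back to Arad, Kitaev, Landau and Vazirani \cite{AKLV}. The treatment of a front resembles the splitting of unitary propagators in \cite{HHKL}.

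We do not prove Haag duality, which can fail for gapped ground states even in its approximate form \cite{WW}. Nor do we address conjugates, modularity, or the notion of anyonic type used in \cite{Drouot}. Our constants are very large, and we make no attempt to compute them.

\section{Setting and results}

Each site of $\bbZ^2$ carries a copy of $\mathbb C^d$. We write $\caA$ for the quasi-local algebra, $\caA_X$ for the subalgebra of a set $X$, and $\bbE_X$ for the trace preserving conditional expectation onto $\caA_X$. Distances refer to the norm $|x|=\max(|x_1|,|x_2|)$. We put $X^{+w}=\{x:\dist(x,X)\le w\}$, and $XY$ stands for $X\cup Y$. The interaction $h$ consists of self-adjoint $h_S\in\caA_S$ with $\|h_S\|\le J$, and $h_S=0$ if the diameter of $S$ exceeds an integer $r_0\geq1$. Its dynamics is denoted by $\tau_t$.

\begin{assum}\label{assum:gap}
There are a state $\omega$ and $g>0$ such that, for all local $a$,
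\[
\omega(a^*[h,a])\ge g\,\big(\omega(a^*a)-|\omega(a)|^2\big).
\]
\end{assum}

Other ground states, gapped or not, may exist. Let $(\caH,\pi,\Omega)$ be the GNS representation of $\omega$. We usually omit $\pi$. The GNS Hamiltonian satisfies $H\Omega=0$ and $H\ge g(1-|\Omega\rangle\langle\Omega|)$, and $\pi$ is irreducible \cite{BR}. Unless stated otherwise, constants $C,c>0$ depend only on $d,r_0,J,g$ and may change from line to line.

\subsection{Superselection sectors}
A cone is the set of lattice points in an open angular sector of the plane.

\begin{defn}
A representation $\sigma$ of $\caA$ satisfies the \emph{superselection criterion} if $\sigma|_{\caA_{\Lambda^c}}$ is unitarily equivalent to $\pi|_{\caA_{\Lambda^c}}$ for every cone $\Lambda$.
\end{defn}

The equivalence classes of irreducible such representations are the types of anyons. They are the simple objects of the category in \cite{Ogata,BCFO}.

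\subsection{Entropies}
For finite $X$ we have $\caH=\caH_X\otimes\caH_{X^c}$, with $\caA_{X^c}$ acting irreducibly on the second factor. Finite and cofinite sets are therefore ordinary subsystems, on which $\Omega$ has density matrices of finite rank. We write $\psi_X$ for the reduced density operator of a state or of a (not necessarily normalized) vector $\psi$. The entropy $S(X)$, the conditional entropy $S(X|Y)$ and the mutual informations $I(X:Z)$, $I(X:Z|Y)$ refer to $\omega$ unless a subscript is shown. For arbitrary disjoint sets, $I(X:Z)$ is the supremum over their finite subsets.

Let $X,Y,Z$ be a partition of $\bbZ^2$ with $XY$ finite. By purity,
\begin{equation}\label{eq:local}
I(X:Z)=S(X)+S(X|Y).
\end{equation}
If $X,T,B$ are disjoint, then $I(X:B|T)\le2S(X)$, and strong subadditivity gives
\begin{equation}\label{eq:two}
I(X:B|T)\le I(X:Z)\qquad\text{if } TB\subset Z\ \text{ or }\ Y\subset T.
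\end{equation}
The root fidelity of $\omega_{XZ}$ and $\omega_X\otimes\omega_Z$ is at least $e^{-I(X:Z)/2}$. By Uhlmann's theorem there are an isometry $V:\caH_Y\to E\otimes E'$ and unit vectors $\alpha\in\caH_X\otimes E$, $\beta\in E'\otimes\caH_Z$ with
\begin{equation}\label{eq:uhlmann}
\langle\alpha\otimes\beta,V\Omega\rangle\ge e^{-I(X:Z)/2}.
\end{equation}
Finally, we use continuity in the form of \cite{Winter}. If $\|\psi_{XT}-\psi'_{XT}\|_1\le\eta$, then
\begin{equation}\label{eq:cont}
|S(X|T)_\psi-S(X|T)_{\psi'}|\le C\sqrt\eta\,(1+\log\dim\caH_X).
\end{equation}

\subsection{Ground states on a torus}
Our second setting is the torus $(\bbZ/L\bbZ)^2$, with a Hamiltonian $H=\sum_Sh_S$ that obeys the same bounds. Here $E_0$ is the lowest eigenvalue, $\Omega$ is a corresponding eigenvector, and $\omega$ is its state.

\begin{assum}\label{assum:torus}
For some integer $1\le\ell\le L$ and $\epsilon=\ell^{-6}$, the following hold.
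\begin{enumerate}
\item[(i)] The spectrum of $H-E_0$ lies in $[0,\epsilon]\cup[g,\infty)$. Let $P$ be the spectral projection for $[0,\epsilon]$, and $p$ its rank.
\item[(ii)] For every square $\Gamma$ of side $\ell$, every $n$ and every $a\in\caA_\Gamma\otimes M_n(\mathbb C)$,
\[
\|(P\otimes1)\,a\,(P\otimes1)-P\otimes(\omega\otimes\mathrm{id})(a)\|\le\epsilon\|a\|.
\]
\end{enumerate}
\end{assum}

Condition (ii) is local indistinguishability in the completely bounded form that is usual for approximate error correction. It follows from the case $n=1$ with error $\epsilon/p$.

\subsection{Results}

\begin{thm}[Finiteness of anyon types]\label{thm:sectors}
There is $N_0=N_0(d,r_0,J,g)$ such that, under Assumption~\ref{assum:gap}, any family of pairwise disjoint nonzero representations satisfying the superselection criterion has at most $N_0$ members. In particular, there are at most $N_0$ types of anyons.
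\end{thm}

Consequently, the finiteness hypothesis in \cite[Theorem~2]{BCFO} is always satisfied. Under the three remaining assumptions of that theorem (a unique gapped ground state, approximate Haag duality and charge conservation), $2\pi\kappa$ is a fraction with denominator at most $N_0$.

\begin{thm}[Topological degeneracy]\label{thm:torus}
Under Assumption~\ref{assum:torus},
\[
\log p\le C\,(L/\ell)^2 .
\]
In particular, if $\ell$ is a fixed fraction of $L$, then $p$ is bounded independently of $L$.
\end{thm}

The exponent is optimal, as is seen from disjoint surface codes on patches of side proportional to $\ell$. Both theorems rest on the following estimate.

\begin{thm}[Decoupling]\label{thm:decoupling}
Let Assumption~\ref{assum:gap} hold, and let $k\in\mathbb N$ and $\delta\in(0,1]$. There are $R_0,c>0$, depending only on $k,\delta,d,r_0,J,g$, with the following property. Let $\caV\subset\mathbb R^2$ be a nonempty set of at most $k$ points, and put $\varrho(x)=\dist(x,\caV)$. If $R\ge R_0$ and $X,Z\subset\bbZ^2$ satisfy
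\begin{equation}\label{eq:pinched}
\dist(x,Z)\ge R+\delta\varrho(x)\qquad\text{for all }x\in X,
\end{equation}
then $I(X:Z)\le e^{-cR}$.
\end{thm}

On the way we obtain the infinite-volume counterpart of the main theorem of \cite{OpenAI}. Here $\partial A$ is the set of lattice edges between $A$ and $A^c$.

\begin{thm}[Area law]\label{thm:area}
Under Assumption~\ref{assum:gap}, $S(A)\le C|\partial A|$ for every finite $A\subset\bbZ^2$.
\end{thm}

\subsection{Outline}
Section~\ref{sec:agsp} constructs the approximate ground state projector. In Section~\ref{sec:collar} we use it to bound the mutual information across thin collars, and we prove Theorem~\ref{thm:area}. Theorems~\ref{thm:decoupling}, \ref{thm:sectors} and \ref{thm:torus} are proved in Sections~\ref{sec:decoupling}, \ref{sec:sectors} and \ref{sec:torus}. The two appendices contain the inputs adapted from \cite{OpenAI}. Assumption~\ref{assum:gap} is in force everywhere except in Section~\ref{sec:torus}.

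\section{Construction of an approximate ground state projector}\label{sec:agsp}

We first replace $h$ by a positive interaction. The following lemma is proved in Appendix~\ref{app:positive}.

\begin{lem}\label{lem:positive}
There are $k_x\in\caA$, $x\in\bbZ^2$, with $0\le k_x\le1$, $k_x\Omega=0$ and
\[
\sup_x\|k_x-\bbE_{\{x\}^{+r}}(k_x)\|=O(r^{-\infty}).
\]
As $\Sigma\nearrow\bbZ^2$ along boxes, $\sum_{x\in\Sigma}k_x$ converges in the strong resolvent sense to an operator $K$ with $K\Omega=0$ and $K\ge c(1-|\Omega\rangle\langle\Omega|)$. All constants depend only on $d,r_0,J,g$.
\end{lem}

Throughout this section, $\gamma\in(0,1]$ is fixed and constants may depend on it. The set $A\neq\emptyset$ has diameter at most $s$, and $s^{3/4}\le w\le s$, where $w$ is larger than a sufficiently big constant. We put $Z=(A^{+w})^c$ and
\[
t=w^{2-\gamma/2},\quad r=\lfloor w^{\gamma/20}\rfloor,\quad b=(2r+1)^3,\quad n=\lfloor w/(8b)\rfloor,\quad t_0=t/n.
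\]

Let $k'_x$ be the conditional expectation of $k_x$ onto the ball around $x$ of radius $r$ if $x\in A^{+2w}$, and of radius $\dist(x,A)/2$ otherwise. Then $0\le k'_x\le1$, and the terms of the second kind are supported in $Z$. Moreover, $\sum_x\|k'_x-k_x\|=O(w^{-\infty})$. Hence $K'_\Sigma=\sum_{x\in\Sigma}k'_x$ converges in the strong resolvent sense to an operator $K'\ge0$ with $\|K'-K\|=O(w^{-\infty})$. The bottom of the spectrum of $K'$ is a simple eigenvalue $E'=O(w^{-\infty})$, with unit eigenvector $\Omega'=\Omega+O(w^{-\infty})$. The rest of the spectrum lies above $c$.

Let $E_1,E_2$ be finite-dimensional auxiliary systems, and let $\Gamma$ be a set with
\begin{equation}\label{eq:Gamma}
A^{+3w/8}\subset\Gamma\subset A^{+5w/8}.
\end{equation}

\begin{prop}\label{prop:agsp}
Let $\chi\in\caH\otimes E_1\otimes E_2$ with $\|\chi\|\le1$ be the product of a vector on $\Gamma E_1$ and a vector on $\Gamma^cE_2$. Then there are a vector $\xi$ and density matrices $\rho$ on $AE_1$ and $\rho'$ on $ZE_2$ such that
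\[
\|\xi-e^{-tK'}\chi\|\le e^{-t},\qquad \xi_{AE_1ZE_2}\le Cs^5\,\rho\otimes\rho' .
\]
\end{prop}

For the proof we use the coordinate $y(x)=\dist(x,A)-w/2$. For $\lambda>0$, the inner and outer regions are $\mathsf I_\lambda=\{y\le-\lambda\}$ and $\mathsf O_\lambda=\{y\ge\lambda\}$.

\begin{defn}
A vector $\xi$ is \emph{$(\lambda,m)$-separated} if $\xi_{\mathsf I_\lambda E_1\mathsf O_\lambda E_2}\le\rho\otimes\rho'$ for positive operators $\rho$ on $\mathsf I_\lambda E_1$ and $\rho'$ on $\mathsf O_\lambda E_2$ with $\Tr\rho\,\Tr\rho'\le m$.
\end{defn}

The complex couplings are values of the polynomial
\[
\Phi(\zeta)=1-\tfrac32\zeta+\tfrac35\zeta^2-\tfrac1{10}\zeta^3 ,
\]
which satisfies
\begin{equation}\label{eq:Phi}
\Phi(0)=1,\qquad\Phi(1)=0,\qquad\re\Phi(e^{i\vartheta})=\tfrac25(1-\cos\vartheta)^3 .
\end{equation}
Fix a box $\Sigma\supset A^{+2w}$. The next lemma advances the fronts by one step.

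\begin{lem}\label{lem:step}
Let $w/8<\lambda\le3w/8-b$, and let $\caL_\lambda=\sum_{x\in\Sigma}\varphi_xk'_x$, where
\[
\varphi_x=\Phi\big(e^{16\pi i(\lambda-|y(x)|)/w}\big)\ \text{ for }x\in A^{+2w},\qquad\varphi_x=1\ \text{ otherwise}.
\]
If $\xi$ is $(\lambda,m)$-separated, then $e^{-t_0\caL_\lambda}\xi$ is $(\lambda+b,e^{4/n}m)$-separated.
\end{lem}

\begin{proof}
\emph{Interaction picture.} Call $x$ \emph{near} if $\lambda-r\le|y(x)|\le\lambda+b+r$, and \emph{central} if $\lambda+r\le|y(x)|<\lambda+b-r$. By \eqref{eq:Phi}, $\re\varphi_x\ge0$ for all $x$. There are at most $Cs^2$ near sites, and they satisfy
\begin{equation}\label{eq:near}
|\varphi_x|\le Cb/w,\qquad\re\varphi_x\le C(b/w)^6 .
\end{equation}
The self-adjoint operator $H_{\rm c}=\sum_{x\text{ central}}(\im\varphi_x)k'_x$ is supported in $\{\lambda\le|y|<\lambda+b\}$. With $U(t')=e^{-it'H_{\rm c}}$ we have $e^{-t'\caL_\lambda}=U(t')\tilde G(t')$, where
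\[
\partial_{t'}\tilde G=-U^*(\caL_\lambda-iH_{\rm c})U\,\tilde G,\qquad\tilde G(0)=1.
\]
The unitary $U(t_0)$ does not change the reduced density operator on $\mathsf I_{\lambda+b}E_1\mathsf O_{\lambda+b}E_2$. It therefore suffices to study $\tilde G(t_0)\xi$.

A \emph{word} $\mathsf w$ is a product of $|\mathsf w|$ operators $k'_x$, its \emph{letters}. The \emph{weight} of an expansion $\sum c_{\mathsf w}\mathsf w$ is $\sum|c_{\mathsf w}|d^{6|\mathsf w|}$. For near $x$ and $0\le t'\le t_0$, expand
\begin{equation}\label{eq:ad}
U^*k'_xU=\sum_{j\ge0}\frac{(it')^j}{j!}\,\mathrm{ad}_{H_{\rm c}}^j(k'_x).
\end{equation}
At order $j$ there are at most $j!\,(4r+1)^{2j}$ nonzero nested commutators, and each consists of $2^j$ words of length $j+1$. By \eqref{eq:near}, the $j$th term has weight at most
\[
d^6\,(Cr^2bt_0/w)^j\le d^6\,(Cr^8t/w^2)^j\le d^6\,2^{-j},
\]
because $r^8t/w^2\le w^{-\gamma/10}$.

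We now write $U^*(\caL_\lambda-iH_{\rm c})U=\caL^0+V_-+V_+$. The operator $\caL^0$ contains the terms $\varphi_xk'_x$ for which $x$ is not near; these commute with $U$. For each near but not central $x$, it also contains the orders $j\le r$ of $i(\im\varphi_x)U^*k'_xU$. These are anti-Hermitian and supported within $2r+2r^2<b/3$ of one of the levels $|y|=\lambda$, $|y|=\lambda+b$. Thus $\caL^0$ is a sum of three operators with nonnegative real parts, supported in
\[
\{y<-\lambda-2b/3\},\qquad\{|y|<\lambda+b/3\},\qquad\{y>\lambda+2b/3\}.
\]
Each of the three generates a propagator of norm at most one.

What remains are the real parts $(\re\varphi_x)U^*k'_xU$ of the near terms and the orders $j>r$ omitted above. We assign them to $V_-$ or $V_+$ according to the sign of $y(x)$. The words in $V_-$ are supported in $\{y<0\}$ and those in $V_+$ in $\{y>0\}$. The weight of each of $V_\pm$ is at most
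\[
Cs^2\big((b/w)^6+2^{-r}\big)\le1/t .
\]
Here we used $s^2\le w^{8/3}$, $b^6\le Cw^{9/10}$ and $t\le w^2$.

\emph{Cutting the Dyson series.} Expand $\tilde G(t_0)$ in powers of $V_-+V_+$. A term is labelled by a list $\alpha$ of times and words from $V_-$, and a list $\beta$ of times and words from $V_+$. It is a coefficient $c_-(\alpha)c_+(\beta)$ times the time ordered product of these words and of propagators of $\caL^0$. Let $|\alpha|$ be the total number of letters in $\alpha$. Then
\begin{equation}\label{eq:dyson}
\int|c_-(\alpha)|\,d^{6|\alpha|}\le e^{t_0/t}=e^{1/n},
\end{equation}
where the integral includes the discrete sums. The same holds for $\beta$.

Consider the levels $\lambda'\in\lambda+b/3+\bbZ$ that lie in $[\lambda+b/3,\lambda+2b/3]$. There are at least $b/3$ of them. A given letter meets both $\mathsf I_{\lambda'}$ and its complement for at most $2r+1$ of these levels. Hence there is a level $\lambda'(\alpha)$ that is crossed by at most $3|\alpha|/(2r+1)^2$ letters of $\alpha$.

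Expand each crossing letter in a unitary operator basis of the part of its support that lies in $\mathsf I_{\lambda'(\alpha)}$. This writes it as a sum of at most $d^{2(2r+1)^2}$ tensor products of contractions. Altogether we get at most $d^{6|\alpha|}$ summands. We do the same for $\beta$ and $\mathsf O_{\lambda''(\beta)}$, and we include the new summation indices in $\alpha$ and $\beta$. By \eqref{eq:dyson},
\[
\tilde G(t_0)=\iint c_-(\alpha)c_+(\beta)\;G_\alpha\otimes G_{\alpha\beta}\otimes G'_\beta,\qquad\|c_\pm\|_1\le e^{1/n}.
\]
The three factors are contractions acting on $\mathsf I_{\lambda'(\alpha)}$, on the region in between, and on $\mathsf O_{\lambda''(\beta)}$. The first depends only on $\alpha$ and the last only on $\beta$.

\emph{Conclusion.} Let $\rho,\rho'$ be as in the definition of separation, and put $\xi^{\alpha\beta}=(G_\alpha\otimes G_{\alpha\beta}\otimes G'_\beta)\xi$. An inequality between density operators survives partial traces and conjugation by $G_\alpha\otimes G'_\beta$. A contraction on the traced out region can only decrease a reduced density operator. Therefore, on $\mathsf I_{\lambda+b}E_1\mathsf O_{\lambda+b}E_2$, the density operator of $\xi^{\alpha\beta}$ is bounded by some $\rho_\alpha\otimes\rho'_\beta$ with $\Tr\rho_\alpha\le\Tr\rho$ and $\Tr\rho'_\beta\le\Tr\rho'$. By the Cauchy--Schwarz inequality, that of $\tilde G(t_0)\xi$ is bounded by
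\[
\|c_-\|_1\|c_+\|_1\Big(\int|c_-(\alpha)|\rho_\alpha\Big)\otimes\Big(\int|c_+(\beta)|\rho'_\beta\Big).
\]
The trace of this operator is at most $e^{4/n}m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:agsp}]
Choose $\Sigma$ so large that $\|e^{-tK'_\Sigma}\chi-e^{-tK'}\chi\|\le e^{-t}/2$. For $z\in\mathbb C$, define
\begin{gather*}
\caL^{(j)}(z)=\sum_{x\in A^{+2w}}\Phi\big(z\,e^{16\pi i(jb-|y(x)|)/w}\big)k'_x+\sum_{x\in\Sigma\setminus A^{+2w}}k'_x,\\
G(z)=e^{-t_0\caL^{(n-1)}(z)}\cdots e^{-t_0\caL^{(0)}(z)} .
\end{gather*}
The function $G$ is entire, and $G(0)=e^{-tK'_\Sigma}$. The second sum in $\caL^{(j)}$ is positive, so $\|G(z)\|\le e^{Cts^2}\le e^{Cs^4}$ for $|z|\le2$. Let $M=\lceil s^5\rceil$ and
\[
\xi=\frac1M\sum_{z^M=1}G(z)\chi .
\]
This average retains only the Taylor coefficients of orders $0,M,2M,\dots$. By Cauchy's estimate, $\|\xi-G(0)\chi\|\le2^{1-M}e^{Cs^4}\le e^{-t}/2$.

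Each $z$ on the unit circle equals $e^{16\pi i\lambda_0/w}$ for some $\lambda_0\in(w/8,w/4]$, and then $\caL^{(j)}(z)=\caL_{\lambda_0+jb}$. By \eqref{eq:Gamma}, $\chi$ is $(\lambda_0,1)$-separated. Applying Lemma~\ref{lem:step} $n$ times shows that $G(z)\chi$ is $(\lambda_0+nb,e^4)$-separated. Since $\lambda_0+nb<w/2$, its density operator on $AE_1ZE_2$ is at most $e^4\rho_z\otimes\rho'_z$ for density matrices $\rho_z,\rho'_z$. Let $\rho,\rho'$ be their averages over the $M$ roots. Then
\[
\xi_{AE_1ZE_2}\le\frac{e^4}M\sum_z\rho_z\otimes\rho'_z\le e^4M\,\rho\otimes\rho'.\qedhere
\]
\end{proof}

\section{Mutual information across a thin collar}\label{sec:collar}

We apply Proposition~\ref{prop:agsp} to a copy of the ground state that has been cut open along the boundary of $\Gamma$. Projecting onto the ground state closes the cut and entangles the two auxiliary systems. This entanglement uses up almost all the correlation that the proposition allows, so that little is left for $A$ and $Z$.

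\begin{prop}\label{prop:collar}
In the setting of Section~\ref{sec:agsp}, suppose that some $\Gamma$ as in \eqref{eq:Gamma} satisfies $S(\Gamma)\le w^{2-\gamma}$. Then $I(A:Z)\le C\log s$.
\end{prop}

\begin{proof}
Let $\Omega'=\sum_i\sqrt{q_i}\,e_i\otimes f_i$ be the Schmidt decomposition across $\Gamma$, and let $S'$ be its entropy. By \eqref{eq:cont}, $S'\le w^{2-\gamma}+1$. By Markov's inequality, the indices with $-\log q_i\le2S'+1$ carry at least half of the weight. Hence there is a set $\mathcal I$ of such indices, of weight at least $1/(4S'+4)$, on which $\log q_i$ varies by at most one. With $m=|\mathcal I|$ and $q=\min_{\mathcal I}q_i$,
\begin{equation}\label{eq:window}
q\ge e^{-2S'-1},\qquad mq\ge\frac1{e(4S'+4)} .
\end{equation}
Take
\[
\chi=\Big(\sum_{i\in\mathcal I}\frac q{q_i\sqrt m}\,e_i\otimes|i\rangle_{E_1}\Big)\otimes\Big(\sum_i\sqrt{q_i}\,f_i\otimes|i\rangle_{E_2}\Big).
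\]
Then $\|\chi\|\le1$, and
\[
|\Omega'\rangle\langle\Omega'|\,\chi=q\,\Omega'\otimes\Psi,\qquad\Psi=\frac1{\sqrt m}\sum_{i\in\mathcal I}|i\rangle_{E_1}|i\rangle_{E_2}.
\]
The vector $\xi$ of Proposition~\ref{prop:agsp} is thus within $2e^{-ct}$ of $e^{-tE'}q\,\Omega'\otimes\Psi$. Since $tE'\le1$ and $S'=o(t)$, we get $\|\xi\|\ge q/4$, and $\hat\xi=\xi/\|\xi\|$ is within $e^{-ct/2}$ of $\Omega'\otimes\Psi$.

The mutual information is at most the relative entropy with respect to any product state. Operator monotonicity of the logarithm and Proposition~\ref{prop:agsp} therefore give
\[
I(AE_1:ZE_2)_{\hat\xi}\le\log(Cs^5/q^2).
\]
By \eqref{eq:cont}, the left side is at least $I(A:Z)_{\Omega'}+2\log m-1$, and $I(A:Z)_{\Omega'}\ge I(A:Z)-1$. Hence $I(A:Z)\le\log(Cs^5)-2\log(mq)$, and \eqref{eq:window} completes the proof.
\end{proof}

Let $S_\square(s)$ be the supremum of the entropies of rectangles whose sides have at most $s$ sites. The bootstrap starts from the following bound, proved in Appendix~\ref{app:subvolume}.

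\begin{lem}\label{lem:subvolume}
There is $\gamma_0=\gamma_0(d,r_0,J,g)\in(0,1)$ such that $S_\square(s)\le Cs^{2-\gamma_0}$.
\end{lem}

\begin{lem}\label{lem:bootstrap}
We have $S_\square(s)\le Cs^{6/5}$. Moreover, if $A$ has diameter at most $s$, where $s\ge2$, and $w\ge s^{3/4}$, then $I(A:(A^{+w})^c)\le C\log s$.
\end{lem}

\begin{proof}
It suffices to consider large $s$. Let $A$ be a rectangle with sides at most $s$, and put $\eta=\gamma_0/8$ and $w=\lceil s^{1-\eta}\rceil$. By Lemma~\ref{lem:subvolume}, Proposition~\ref{prop:collar} applies with $\Gamma=A^{+w/2}$ and $\gamma=\gamma_0/2$. The collar $Y=A^{+w}\setminus A$ is a disjoint union of at most $Cs/w$ rectangles with sides at most $w$. By \eqref{eq:local}, $S(A)\le S(Y)+I(A:(A^{+w})^c)$, so
\[
S_\square(s)\le C\,\frac sw\,S_\square(w)+C\log s .
\]
This improves a bound $Cs^{1+\theta}$ with $\theta>0$ to $Cs^{1+(1-\eta)\theta}$. Finitely many iterations give the first claim.

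For the second claim we may take $w=s^{3/4}$. Let $\Gamma$ be the union of the squares of a grid of mesh $\lfloor w/8\rfloor$ that meet $A^{+3w/8}$. Then \eqref{eq:Gamma} holds, and $S(\Gamma)\le C(s/w)^2w^{6/5}=Cw^{28/15}$. Proposition~\ref{prop:collar} applies with $\gamma=1/10$.
\end{proof}

Next we estimate the cost of attaching a square to a region. Let $Q$ be a square of side $u$, and let $\hat Q$ be the union of $Q$ and its eight neighbours of the same size. Define
\[
\Delta(u)=\sup I(Q:\hat Q^c|T),
\]
where the supremum is over all positions of $Q$ and all unions $T$ of neighbours of $Q$. This is the quantity that vanishes by axiom A1 of \cite{SKK}. By purity, $I(Q:\hat Q^c|T)$ depends only on $\omega_{\hat Q}$.

A \emph{$u$-cell} is a square of the standard dyadic grid of mesh $u\in\{1,2,4,\dots\}$. Suppose that $T$ and $B$ are disjoint unions of $u$-cells, each finite or cofinite, and that $Q$ is a $u$-cell with $\hat Q\cap B=\emptyset$. The chain rule and strong subadditivity give
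\begin{equation}\label{eq:attach}
I(TQ:B)\le I(T:B)+\Delta(u).
\end{equation}

\begin{lem}\label{lem:Delta}
$\Delta(u)\le Cu^{9/10}$.
\end{lem}

\begin{proof}
Let $\varrho$ be the distance to the four corners of $Q$, which we regard as points of $(\bbZ+\frac12)^2$. For an integer $w\le u/2$, set
\[
N=\{\varrho<w\}\setminus T,\qquad X=\{x\in Q\setminus N:\dist(x,T)\ge\varrho(x)\},\qquad X'=Q\setminus NX .
\]
The set $N\subset\hat Q$ consists of at most $16$ squares of side $w$. For $x\in Q$, the sites at distance less than $\varrho(x)$ from $x$ lie in the union of $Q$ and a single neighbour. If $x\in X'$, that neighbour belongs to $T$. Hence
\begin{equation}\label{eq:XX}
\begin{aligned}
\dist(x,T\hat Q^c)&\ge\varrho(x)>w&&\text{for }x\in X,\\
\dist(x,(QT)^c)&\ge\varrho(x)>w&&\text{for }x\in X'.
\end{aligned}
\end{equation}
Add $X$, $N$ and $X'$ to $T$ in this order. Use the first case of \eqref{eq:two} for $X$ and the second case for $X'$. This gives
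\begin{equation}\label{eq:three}
I(Q:\hat Q^c|T)\le I(X:T\hat Q^c)+2S(N)+I(X':(QT)^c).
\end{equation}
For large $u$ take $w=\lceil u^{3/4}\rceil$ and apply Lemma~\ref{lem:bootstrap} to all three terms. For bounded $u$ the claim is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:area}]
Call a cell positive if more than half of its sites belong to $A$, and negative otherwise. Let $T_u$ be the union of the $u$-cells that are positive together with their eight neighbours. Define $B_u$ in the same way with negative cells. No cell of $T_u$ is a neighbour of a cell of $B_u$, and $T_u=\emptyset$ for large $u$.

Let $Q$ be a $u$-cell in $T_u\setminus T_{2u}$ or in $B_u\setminus B_{2u}$. Its parent cell and the eight neighbours of the parent form a square of side $6u$, which contains at least $u^2/2$ sites of both $A$ and $A^c$. By the isoperimetric inequality in a square, it contains at least $cu$ edges of $\partial A$. So there are at most $C|\partial A|/u$ such cells $Q$. Attach them one at a time to $T_u\cap T_{2u}$ and $B_u\cap B_{2u}$. By \eqref{eq:attach} and Lemma~\ref{lem:Delta},
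\[
I(T_u:B_u)\le I(T_{2u}:B_{2u})+C|\partial A|\,u^{-1/10}.
\]
Summing over dyadic $u$ gives $I(T_1:B_1)\le C|\partial A|$. Finally, $T_1\subset A$, $B_1\subset A^c$, and at most $C|\partial A|$ sites lie outside $T_1B_1$. Hence $2S(A)=I(A:A^c)\le C|\partial A|$.
\end{proof}

\section{Decoupling of regions that nearly touch}\label{sec:decoupling}

A mutual information that is small compared with an available margin can be made exponentially small by giving up that margin. The proof is the clustering argument of \cite{HK}, applied to a swap of two copies of the system.

\begin{lem}\label{lem:amplify}
Let $T^+,Y,B^+$ be a partition of $\bbZ^2$ with $T^+Y$ finite and $\dist(T^+,B^+)>r_0$. Let $T\subset T^+$ and $B\subset B^+$, and suppose that $\dist(Y,TB)\ge u$. Then
\[
\|\omega_{TB}-\omega_T\otimes\omega_B\|_1\le Ce^{2I(T^+:B^+)}\Big(e^{-cu}+\sum_{x\in Y}e^{-\dist(x,TB)/2}\Big).
\]
\end{lem}

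\begin{proof}
Take two copies of the system, with state $\hat\omega=\omega\otimes\omega$ and Hamiltonian $\hat H=H\otimes1+1\otimes H$. Its gap is at least $g$, and we still write $\tau_t$ for the dynamics. Let $F_X$ exchange the two copies of a subsystem $X$. With $V$ as in \eqref{eq:uhlmann} for the partition $T^+,Y,B^+$, put
\[
\mathsf F=(V\otimes V)^*F_{T^+E}\,(V\otimes V).
\]
This is $F_{T^+}$ times a contraction supported in $Y$. The number $\hat\omega(\mathsf F)$ is the purity of $(V\Omega)_{T^+E}$, which has an eigenvalue of size at least $e^{-I(T^+:B^+)}$. Thus
\begin{equation}\label{eq:purity}
\hat\omega(\mathsf F)\ge e^{-2I(T^+:B^+)}.
\end{equation}

Let $a\in\caA_{TB}$ be local with $\|a\|\le1$, and let it act on the first copy. Put $a'=F_{T^+}aF_{T^+}$, so that $\hat\omega(a)=\omega(a)$ and $\hat\omega(a')=(\omega_T\otimes\omega_B)(a)$. Let $\tau^0$ be the dynamics obtained by deleting the terms of $h$ that meet $Y$. Every remaining term is supported in $T^+$ or in $B^+$. Its sum over the two copies commutes with $F_{T^+}$, and so
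\[
\tau^0_t(a)\,\mathsf F=\mathsf F\,\tau^0_t(a').
\]
Duhamel's formula and the Lieb--Robinson bound \cite{NOS} give a constant $v>0$ with
\[
\|\tau_t(a)-\tau_t^0(a)\|\le Ce^{v|t|}\sum_{x\in Y}e^{-\dist(x,TB)},
\]
and likewise for $a'$. The difference of $\hat\omega(\tau_t(a)\mathsf F)$ and $\hat\omega(\mathsf F\tau_t(a'))$ obeys the same bound.

Average over $t$ with a centred Gaussian of variance $u/v^2$. The average of $e^{v|t|}$ is at most $2e^{u/2}$. The average of $e^{\pm it\hat H}$ is within $e^{-cu}$ of the projection onto $\Omega\otimes\Omega$. The two expectations therefore average to $\hat\omega(a)\hat\omega(\mathsf F)$ and $\hat\omega(\mathsf F)\hat\omega(a')$, up to errors $e^{-cu}$. Now divide by $\hat\omega(\mathsf F)$, use \eqref{eq:purity}, and take the supremum over $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decoupling}]
We shrink the necks by a factor of two at a time. Constants $C_1$ in this proof may also depend on $k$ and $\delta$. We may assume that $X$ is finite and nonempty, and that $Z$ is the largest set satisfying \eqref{eq:pinched}. Then $Z$ is cofinite. The function
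\[
f(x)=\dist(x,Z)-\dist(x,X)
\]
is $2$-Lipschitz and bounded above. For dyadic $u$, and with $\theta=\delta/2$, put
\[
q_u=\sqrt{u(u+\theta\varrho)},\qquad\mu_u=\theta\varrho+30u-q_u,\qquad\nu_u=\theta\varrho+10u-\tfrac65q_u .
\]
The functions $\mu_u,\nu_u$ are $1$-Lipschitz. From $q_u\le u+\theta\varrho/2$ and $q_{2u}\ge\frac75q_u$ we get $\mu_u\ge29u$, $\nu_u\ge8u$ and
\begin{equation}\label{eq:margins}
\mu_u-\nu_u=20u+\tfrac15q_u,\qquad\nu_u-\mu_{2u}\ge\tfrac15q_u-50u .
\end{equation}
Define
\[
T_u=\{f\ge\mu_u\},\qquad B_u=\{-f\ge\mu_u\},\qquad I_u=I(T_u:B_u).
\]
The set $T_u$ is finite, and it is empty for large $u$. The set $B_u$ is cofinite because $\theta<1$. We compare $I_u$ with $I_{2u}$ for $u>r_0$.

Let $T^+$ be the union of the $u$-cells that meet $\{f\ge\nu_u\}$, and $B^+$ the union of those that meet $\{-f\ge\nu_u\}$. On $T^+$ we have $f\ge\nu_u-3u\ge5u$, and the same holds for $-f$ on $B^+$. Hence $\dist(T^+,B^+)\ge5u$. A cell of $T^+$ that is not contained in $T_{2u}$ has a point where $\nu_u-3u<\mu_{2u}$. By \eqref{eq:margins}, $q_u\le265u$ at this point, so that $\varrho\le C_1u$. There are at most $C_1$ such cells, and the same is true for $B^+$. Attaching them one at a time, we obtain from \eqref{eq:attach}
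\[
I(T^+:B^+)\le I_{2u}+C_1\Delta(u).
\]

We have $T_u\subset T^+$ and $B_u\subset B^+$, and $|f|<\nu_u$ on $Y=(T^+B^+)^c$. Since $|f|-\mu_u$ is $3$-Lipschitz, \eqref{eq:margins} shows that $\dist(x,T_uB_u)\ge6u+q_u(x)/15$ for $x\in Y$. As $q_u\ge\sqrt{\theta\varrho}$, the sum in Lemma~\ref{lem:amplify} is at most $C_1e^{-3u}$. Therefore
\begin{equation}\label{eq:trace}
\|\omega_{T_uB_u}-\omega_{T_u}\otimes\omega_{B_u}\|_1\le C_1e^{2I_{2u}+C_1\Delta(u)}\,e^{-cu}.
\end{equation}

To return to the mutual information, put $T'=T_u\cap T_{2u}$ and $B'=B_u\cap B_{2u}$. Then
\[
I_u=I(T':B')+I(T_u\setminus T':B'|T')+I(B_u\setminus B':T_u|B').
\]
The first term is at most $I_{2u}$. The other two vanish in the state $\omega_{T_u}\otimes\omega_{B_u}$. On $T_u\setminus T'$ and $B_u\setminus B'$ we have $\mu_u<\mu_{2u}$, so these sets lie in $\{\varrho\le C_1u\}$ and have at most $C_1u^2$ sites. Hence \eqref{eq:cont} and \eqref{eq:trace} give
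\begin{equation}\label{eq:recursion}
I_u\le I_{2u}+C_1u^2\,e^{I_{2u}+C_1\Delta(u)}\,e^{-cu}.
\end{equation}
By Lemma~\ref{lem:Delta}, the last term is at most $e^{-cu/2}$ whenever $I_{2u}\le1$ and $u$ exceeds a constant $u_0$. We start from $I_u=0$ at large $u$. After increasing $u_0$ if necessary, downward induction gives $I_u\le2e^{-cu/2}\le1$ for all dyadic $u\ge u_0$.

Finally, choose a dyadic $u\in(R/120,R/60]$. Then $\mu_u\le(R+\delta\varrho)/2$, and $X\subset T_u$ by \eqref{eq:pinched}. If $z\in Z$ and $x\in X$ is closest to $z$, then $|z-x|\ge R+\delta\varrho(z)-|z-x|$. Hence $Z\subset B_u$, and $I(X:Z)\le I_u$.
\end{proof}

As a first application we obtain a split property for cones; see \cite{NO} for the role of such properties in the theory of sectors.

\begin{cor}
Let $\Lambda,\Lambda'$ be disjoint cones whose closed intervals of directions are disjoint. Then $I(\Lambda:\Lambda')<\infty$, and $\omega|_{\caA_{\Lambda\Lambda'}}$ is quasi-equivalent to $\omega|_{\caA_\Lambda}\otimes\omega|_{\caA_{\Lambda'}}$.
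\end{cor}

\begin{proof}
After we remove finitely many sites from $\Lambda$, \eqref{eq:pinched} holds with $\caV=\{0\}$, some $\delta>0$, and $R$ as large as we wish. By Pinsker's inequality, the two states are then at distance less than $2$. They are factor states because $\omega$ is pure, so they are quasi-equivalent. Restoring finitely many sites affects neither conclusion.
\end{proof}

\section{Finiteness of the number of sectors}\label{sec:sectors}

The states of an anyon sector need not be gapped ground states. Decoupling can nevertheless be transferred to them wherever they look like $\omega$.

\begin{lem}\label{lem:transfer}
Let $X,Y,Z$ be a partition of $\bbZ^2$ with $XY$ finite and $I(X:Z)\le\eta$. There is a quantum channel $\caR$ from $Y$ to $XY$ with the following property. If $\psi$ is a state on $\caA$ with $\|\psi_{XY}-\omega_{XY}\|_1\le\eta$, and $Z'\subset Z$ is finite, then
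\[
\|\psi_{XZ'}-\omega_X\otimes\psi_{Z'}\|_1\le C\sqrt\eta,\qquad\|\caR(\psi_{YZ'})-\psi_{XYZ'}\|_1\le C\sqrt\eta .
\]
\end{lem}

\begin{proof}
By \eqref{eq:uhlmann}, $\|V\Omega-\alpha\otimes\beta\|\le\sqrt\eta$. Let $\caR$ apply $V$, discard $E$, prepare $\alpha$ on $XE$, and then apply a channel that is a left inverse of conjugation by $V$. Both estimates hold for $\psi=\omega$ with $Z$ in place of $Z'$, the first by Pinsker's inequality. They are preserved when a channel acts on $Z$. Since $\Omega$ purifies $\omega_{XY}$, they hold for every extension of $\omega_{XY}$ to $XYZ'$. By Uhlmann's theorem, one such extension is within $C\sqrt\eta$ of $\psi_{XYZ'}$.
\end{proof}

The next proof combines the annulus of Levin and Wen \cite{LW} with the two-colour tiling of \cite{BPT}. The sectors can be distinguished on a large annulus. We show that all the information that distinguishes them passes through four small necks.

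\begin{proof}[Proof of Theorem~\ref{thm:sectors}]
Let $\eta>0$ be a small numerical constant, to be fixed at the end. Choose an integer $R$ such that Theorem~\ref{thm:decoupling}, with $k=4$ and $\delta=1/6$, gives $I(X:Z)\le\eta$. Let $\sigma_1,\dots,\sigma_n$ be pairwise disjoint representations satisfying the superselection criterion, and let $\psi^j$ be a vector state of $\sigma_j$. We use the criterion only for the two cones $\Lambda_\pm=\{\pm x_1>2|x_2|\}$.

\emph{Choice of an annulus.} On $\caA_{\Lambda_\pm^c}$, the state $\psi^j$ coincides with a vector state of $\pi$. By Kadison's transitivity theorem, every unit vector in $\caH$ is a limit of vectors $U\Omega$ with $U$ a local unitary. Hence there is an integer $m\geq1$ such that, for all $j$ and both signs,
\begin{equation}\label{eq:agree}
\|\psi^j-\omega\|\le\eta\quad\text{on the algebra of }\{|x|\ge m/2\}\setminus\Lambda_\pm .
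\end{equation}
The algebra $\caA$ is a full matrix algebra over $\caA_{\{|x|\ge m\}}$, so the $\sigma_j$ remain pairwise disjoint on this subalgebra. By Kaplansky's theorem, the operator $\bigoplus_j j\cdot1$ in the representation $\bigoplus_j\sigma_j$ is a strong limit of local self-adjoint elements of the subalgebra. Take spectral projections of such an element. This gives $m'>m$ and mutually orthogonal projections $\Pi_j$, supported in
\[
\mathbb A=\{m\le|x|\le m'\},
\]
with $\psi^j(\Pi_j)\ge3/4$. We have no control over $m$ or $m'$, and none is needed.

\emph{Tiling.} Let $\caV=\{(0,\pm m),(0,\pm m')\}$ and $\varrho=\dist(\cdot,\caV)$, so that $\varrho(x)\ge|x_1|$. Partition $\mathbb A$ into
\begin{gather*}
N=\{x\in\mathbb A:\varrho(x)\le6R\},\qquad L_\pm=\{x\in\mathbb A\setminus N:\pm x_1=\varrho(x)\},\\
W=\{x\in\mathbb A\setminus N:|x_1|<\varrho(x)\}.
\end{gather*}
The set $W$ consists of two diamonds on the vertical axis, with their tips removed. The sets $L_\pm$ are the remaining right and left parts of the annulus. The necks $N$ have at most $4(12R+1)^2$ sites.

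Put $Z_L=\{x_1>0\}\cup\{|x|<m/2\}\cup\{|x|>2m'\}$. For $x\in L_-$ we have $\varrho(x)=|x_1|\le|x|\le m'$, and so $\dist(x,Z_L)\ge\varrho(x)/2$.

Put $Z_W=\mathbb A^c\cup\Lambda_+$. For $x\in W$ we have
\[
|x_1|<\varrho(x)=\min(|x_2|-m,\,m'-|x_2|)\le|x_2| .
\]
Thus $\dist(x,\mathbb A^c)\ge\varrho(x)$. The function $x_1-2|x_2|$ is $3$-Lipschitz and at most $-|x_2|$ on $W$, so also $\dist(x,\Lambda_+)\ge\varrho(x)/3$.

Outside $N$ we have $\varrho/3\ge R+\varrho/6$. Theorem~\ref{thm:decoupling} therefore yields
\[
I(L_-:Z_L)\le\eta,\qquad I(W:Z_W)\le\eta .
\]
Both $Z_L^c$ and $Z_W^c$ lie in $\{|x|\ge m/2\}\setminus\Lambda_+$. By \eqref{eq:agree}, Lemma~\ref{lem:transfer} applies to every $\psi^j$ in both cases.

\emph{Counting.} Apply the first estimate of the lemma with $X=L_-$ and $Z'=L_+$, and use \eqref{eq:agree} on $L_+$, which avoids $\Lambda_-$. We find that $\psi^j_{L_-L_+}$ is within $C\sqrt\eta$ of
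\[
\rho=\omega_{L_-}\otimes\omega_{L_+},
\]
which does not depend on $j$. By Uhlmann's theorem, $\rho$ has an extension $\rho^j$ to $L_-L_+N=\mathbb A\setminus W$ that is within $C\eta^{1/4}$ of $\psi^j$. Like every extension, it satisfies $\rho^j\le D\,\rho\otimes1_N$, where $D=d^{|N|}$.

Apply the second estimate with $X=W$ and $Z'=\mathbb A\cap\Lambda_+$. It gives a channel $\caR$ from $\mathbb A\setminus W$ to $\mathbb A$, independent of $j$, such that $\|\caR(\rho^j)-\psi^j_{\mathbb A}\|_1\le C\eta^{1/4}$. The constant here is numerical, and we fix $\eta$ so that the right side is at most $1/4$. Then
\[
\frac n2\le\sum_j\Tr\big(\caR(\rho^j)\Pi_j\big)\le D\,\Tr\caR(\rho\otimes1_N)=D^2 .
\]
The theorem follows with $N_0=2d^{8(12R+1)^2}$.
\end{proof}

\section{Degeneracy on the torus}\label{sec:torus}

We now work under Assumption~\ref{assum:torus}. For bounded $\ell$, Theorem~\ref{thm:torus} follows from $p\le d^{L^2}$, so we may take $\ell$ large. The error $\epsilon$ is too big to repeat Section~\ref{sec:collar} at scale $\ell$. Instead, we take the small scales from the plane, and reach the large ones by induction with the argument of Section~\ref{sec:decoupling}.

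We identify a square of side $\ell$ in the torus with a box in $\bbZ^2$, and treat its exterior as a single system. Entropies refer to $\Omega$, and $\Delta(u)$ is the supremum over all squares of side $u$ in the torus.

\begin{lem}\label{lem:torus}
There are a numerical constant $C_0\ge10$ and constants $R,\ell_0$ such that the following holds for $\ell\ge\ell_0$. Let $\caV$ consist of four points, and let $X\cup\caV$ have diameter at most $D$, where $R\le D\le\ell/C_0$. If $\dist(x,Z)\ge R+\varrho(x)/2$ for all $x\in X$, then $I(X:Z)\le1$.
\end{lem}

\begin{proof}
\emph{Small scales.} Consider a sequence of systems with $\ell\to\infty$, centred at arbitrary sites. Along a subsequence, the interactions and the local density matrices converge. For local $a$, Assumption~\ref{assum:torus} gives
\[
\omega(a^*[H,a])\ge g\big(\omega(a^*a)-\|Pa\Omega\|^2\big),\qquad\|Pa\Omega\|\le|\omega(a)|+\epsilon\|a\| .
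\]
So the limit satisfies Assumption~\ref{assum:gap}, and Lemma~\ref{lem:Delta} applies to it. Recall that $I(Q:\hat Q^c|T)$ is a continuous function of $\omega_{\hat Q}$. Hence there is a constant $C_*$ such that, for every $s_0$,
\begin{equation}\label{eq:base}
\Delta(u)\le C_*u^{9/10}\quad\text{for }u\le s_0,\text{ provided that }\ell\ge\ell_1(s_0).
\end{equation}

\emph{Amplification.} If $T^+Y$ lies in a square of side $\ell/2$ and $u\le\ell$, then Lemma~\ref{lem:amplify} holds with $e^{-cu}+\epsilon$ in place of $e^{-cu}$. Indeed, the Gaussian average of $e^{\pm it(\hat H-2E_0)}$ is within $e^{-cu}+Cu\epsilon^2$ of $\hat P=P\otimes P$. The operator $\mathsf F$ is supported in the two copies of $T^+Y$. Applying Assumption~\ref{assum:torus}(ii) to each copy gives $\|\hat P\mathsf F\hat P-\hat\omega(\mathsf F)\hat P\|\le2\epsilon$. The rest of the proof is unchanged.

\emph{Decoupling.} Run the proof of Theorem~\ref{thm:decoupling} with $k=4$ and $\delta=1/2$. Here $f\le\max_{x\in X}\dist(x,Z)\le3D$, so $T_u=\emptyset$ unless $u\le D/9$. For the remaining $u$, all finite sets in that proof lie within a numerical multiple of $D$ from $X$, and this determines $C_0$. We obtain \eqref{eq:recursion} with $e^{-cu}+\sqrt\epsilon$ in place of $e^{-cu}$. Suppose that, for some $M$,
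\begin{equation}\label{eq:hyp}
\Delta(u)\le\min(C_*u^{9/10},M)\quad\text{for all dyadic }u<D .
\end{equation}
There is a constant $u_0$, independent of $M$, such that $u\ge u_0$ and $I_{2u}\le1$ imply
\[
I_u\le I_{2u}+e^{-cu/2}+C_1u^2e^{1+C_1M}\ell^{-3}.
\]
We take $u_0$ to be an integer so large that the terms $e^{-cu/2}$ sum to at most $1/2$ over dyadic $u\ge u_0$, and we put $R=120u_0$. The last terms sum to at most $1/2$ if $\ell\ge\ell_2(M)$. Thus \eqref{eq:hyp} implies the conclusion of the lemma, with $R$ independent of $M$.

\emph{Induction on the scale.} Let $u$ be dyadic with $4R\le u\le\ell/C_0$, and suppose that \eqref{eq:hyp} holds with $D=u$. Use \eqref{eq:three} with $w=2R$. By \eqref{eq:XX}, the result just obtained applies to both $X$ and $X'$. Hence
\[
\Delta(u)\le M_0:=2+128R^2\log d .
\]
Choose $s_0\ge4R$ with $M:=C_*s_0^{9/10}\ge M_0$, and let $\ell\ge\max(\ell_1(s_0),\ell_2(M))$. The bound in \eqref{eq:hyp} holds for $u\le s_0$ by \eqref{eq:base}. By induction it holds for all dyadic $u\le\ell/C_0$.
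\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
We can now follow \cite{BPT}. Let $D=\lfloor\ell/C_0\rfloor$. Divide the torus into an $m\times m$ checkerboard of rectangles with sides between $D/2$ and $D$, where $m\le CL/\ell$ is even. Let $N$ be the set of sites within $2R$ of a corner, so that $|N|\le Cm^2$. A \emph{tile} is a rectangle with $N$ removed. Let $U_1$ and $U_2$ be the unions of the black and of the white tiles.

For a tile $X$, let $\caV$ be the set of corners of its rectangle. Let $Z$ be the complement of the union of this rectangle and the four rectangles that share a side with it. Then $Z$ contains all other tiles of the same colour, and $\dist(x,Z)\ge\varrho(x)\ge R+\varrho(x)/2$ on $X$. By Lemma~\ref{lem:torus}, $I(X:Z)\le1$.

Let $\Psi$ be maximally entangled between the range of $P$ and an auxiliary system $E$. On squares of side $\ell$, its density matrices are within $\epsilon$ of those of $\omega$. By \eqref{eq:local} and \eqref{eq:cont}, $I(X:ZE)_\Psi\le2$. The chain rule then gives $I(U_i:E)_\Psi\le m^2$ for $i=1,2$. Since $\Psi$ is pure,
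\[
2\log p=I(U_1:E)_\Psi+I(U_2N:E)_\Psi\le2m^2+2|N|\log d\le C(L/\ell)^2 .\qedhere
\]
\end{proof}

\appendix

\section{A positive interaction}\label{app:positive}

We prove Lemma~\ref{lem:positive}. The filter is that of \cite[Appendix~D]{Kitaev}, and the passage to absolute values is from \cite{OpenAI}. An observable is \emph{almost local} if its distance from $\caA_{\{0\}^{+r}}$ is $O(r^{-\infty})$.

Put $h_x=\sum_{S\ni x}h_S/|S|$. Let $f$ be a real Schwartz function with $\int f=1$ whose Fourier transform is supported in $(-g,g)$, and define
\[
m_x=\int f(t)\,\tau_t(h_x)\,dt-\omega(h_x).
\]
The gap gives $m_x\Omega=0$. By the Lieb--Robinson bound, $m_x$ is almost local around $x$, uniformly in $x$. For almost local $a$ we have $\sum_x[m_x,a]=[h,a]$, since the generator commutes with $\tau_t$.

Let $k_x=|m_x|/C$, where $C\ge\sup_x\|m_x\|$. Then $0\le k_x\le1$ and $k_x\Omega=0$. For self-adjoint operators we have $\||m|-|m'|\|\le\|m^2-m'^2\|^{1/2}$, so the $k_x$ are uniformly almost local as well.

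The $k_x$ generate a dynamics $\tau^k$, which is the pointwise norm limit of the finite-volume dynamics $\tau^{k,\Sigma}$ and preserves the almost local observables \cite[Appendix~E]{KS}. With $K_\Sigma=\sum_{x\in\Sigma}k_x$,
\[
e^{itK_\Sigma}a\Omega=\tau^{k,\Sigma}_t(a)\Omega\longrightarrow\tau_t^k(a)\Omega=:e^{itK}a\Omega .
\]
Hence $K_\Sigma\to K$ in the strong resolvent sense, and $K\Omega=0$. The vectors $a\Omega$ with $a$ almost local form a dense invariant subspace of the domain of $K$, and therefore a core. On this core,
\[
C\langle a\Omega,Ka\Omega\rangle=\sum_x\omega(a^*|m_x|a)\ge\sum_x\omega(a^*m_xa)=\langle a\Omega,Ha\Omega\rangle .
\]
Thus $K\ge(g/C)(1-|\Omega\rangle\langle\Omega|)$.\qed

\section{An entropy bound below the volume}\label{app:subvolume}

We prove Lemma~\ref{lem:subvolume}. The argument follows \cite[Section~3]{OpenAI}. We give it in full because it is needed here in infinite volume.

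\begin{lem}\label{lem:buffer}
There is an integer $b=b(d,r_0,J,g)$ such that every square $A$ of side $s$ satisfies
\[
S(A\,|\,A^{+br_0s}\setminus A)\le\tfrac12S(A)+Cs .
\]
\end{lem}

\begin{proof}
For $s<j\le bs$, put $X_j=A^{+jr_0}$ and $a_j=2/(j\mathsf h)$, where $\mathsf h=\sum_{s<j\le bs}1/j\ge\log(b/2)$. Then $\sum a_j=2$ and $\sum ja_j^2=4/\mathsf h$. For large $b$ we have $a_j\le1/2$. For density matrices $\rho_j$ on $X_j$ and $s<m\le bs$, define
\[
L_j=\rho_j^{a_j/2},\qquad L=L_m\cdots L_{s+1},\qquad\mathcal N_m=\max\|L\Omega\| .
\]
We bound $\mathcal N_{bs}$ from both sides.

\emph{Maximizers have low energy.} For $\eta>0$, maximize $\log\|L\Omega\|^2+\eta\sum_j\log\det\rho_j$ over invertible $\rho_j$. Let $\phi$ be the state of the resulting vector $L\Omega/\|L\Omega\|$. We claim that $\rho_j$ is proportional to $a_j\phi_{X_j}+\eta$.

Suppose that this holds for all indices larger than $j$. Then $L_i$ commutes with $\phi_{X_i}$ for $i>j$, so conjugation by $L_m\cdots L_{j+1}$ does not change $\phi$ on $\caA_{X_{j+1}}$. A variation $\dot L_j$ therefore changes $\log\|L\Omega\|^2$ by $2\re\phi(\dot L_jL_j^{-1})$. Varying by unitary conjugations shows that $L_j^{-1}\phi_{X_j}L_j$ is Hermitian, that is, $[\rho_j,\phi_{X_j}]=0$. Varying the eigenvalues of $\rho_j$ then proves the claim.

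Since $H\Omega=0$, the energy of $\phi$ is the finite sum $\sum_S\phi(h_S-Lh_SL^{-1})$. Let $X_j$ be the first of the sets that meets $S$. Then $S\subset X_{j+1}$, and the preceding paragraph gives $\phi(Lh_SL^{-1})=\phi(L_jh_SL_j^{-1})$. This equals $\phi(h_S)$ if $S\subset X_j$. There remain at most $Cj$ terms for each $j$. For such a term, consider
\[
F(\zeta)=\phi(\rho_j^{\zeta}h_S\rho_j^{-\zeta}).
\]
Write $h_S$ as a bounded sum of products $v\otimes v'$ across the boundary of $X_j$, with $v,v'$ bounded. Let $q_i$ be the Schmidt weights of $\phi$ across this boundary. The ratio of two eigenvalues of $\rho_j$ lies between $1$ and the corresponding ratio of the $q_i$. For $|\re\zeta|\le1/2$, the contribution of a product is therefore bounded, in the Schmidt bases, by
\[
\sum_{i,i'}\max(q_i,q_{i'})\,|v_{ii'}|\,|v'_{ii'}|\le2\|v\|\|v'\| .
\]
So $|F|\le C$ on this strip. Since $\overline{F(\zeta)}=F(-\bar\zeta)$, Cauchy's estimate gives $|\re F(a_j/2)-F(0)|\le Ca_j^2$.

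The energy of $\phi$ is thus at most $E=C\sum_jja_j^2$, where $C$ does not depend on $b$. Fix $b$ so that $E\le g/2$. By the gap, $|\langle\Omega,L\Omega\rangle|^2\ge(1-E/g)\|L\Omega\|^2$. Letting $\eta\to0$, we obtain
\begin{equation}\label{eq:overlap}
\mathcal N_m\le(1-E/g)^{-1/2}\max|\langle\Omega,L\Omega\rangle| .
\end{equation}

\emph{Upper bound.} For a single set $X_j$ and $0<a\le a_j$, let $n_j(a)=\max\|\rho^{a/2}\Omega\|$. The proof of \eqref{eq:overlap} applies to this case with $E=Cja^2$, and gives
\[
\log n_j(a)\le2\log n_j(a/2)+Cja^2/g .
\]
By H\"older duality, $n_j(a)^2$ is the Schatten norm of $\omega_{X_j}$ of order $1/(1-a)$. Hence $a^{-1}\log n_j(a)\to-S(X_j)/2$ as $a\to0$. Iterating the inequality gives $\log n_j(a_j)\le-a_jS(X_j)/2+1$.

Next, $|\langle\Omega,L\Omega\rangle|\le\|L_m\Omega\|\,\|L_{m-1}\cdots L_{s+1}\Omega\|$. So \eqref{eq:overlap} gives $\mathcal N_m\le\sqrt2\,n_m(a_m)\,\mathcal N_{m-1}$, where $\mathcal N_s=1$. Therefore
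\begin{equation}\label{eq:upper}
\log\mathcal N_{bs}^2\le-\sum_ja_jS(X_j)+Cs .
\end{equation}

\emph{Lower bound.} Let $e$ be a unit eigenvector of $\omega_A$ with eigenvalue $q_e>0$, and let $\psi^e$ be the normalized projection of $\Omega$ onto $e$. Let $\mathcal N^e$ be the maximum defined as $\mathcal N_{bs}$, but for the vector $\psi^e$ and the nested sets $X_j\setminus A$. Choosing $\rho_j=|e\rangle\langle e|\otimes\rho'_j$ shows that $\mathcal N_{bs}\ge\sqrt{q_e}\,\mathcal N^e$.

For invertible density matrices $\rho'_j$ on $X_j\setminus A$, consider the analytic function
\[
\zeta\mapsto(\rho'_{bs})^{a_{bs}\zeta/2}\cdots(\rho'_{s+1})^{a_{s+1}\zeta/2}\,\psi^e .
\]
Its norm is $1$ on $\re\zeta=0$. On $\re\zeta=1$ it is at most $\mathcal N^e$, because the unitary factors can be moved to the left, where they only conjugate the density matrices of larger sets. Apply the three lines theorem and differentiate at $\zeta=0$. This gives $\log(\mathcal N^e)^2\ge\sum_ja_j\langle\psi^e,(\log\rho'_j)\psi^e\rangle$. Letting $\rho'_j$ tend to the reduced density matrices of $\psi^e$, we get
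\[
\log\mathcal N_{bs}^2\ge\log q_e-\sum_ja_jS(X_j\setminus A)_{\psi^e}.
\]
Now average over $e$ with the weights $q_e$. By concavity of the entropy,
\[
\log\mathcal N_{bs}^2\ge-S(A)-\sum_ja_jS(X_j\setminus A).
\]

Together with \eqref{eq:upper}, this gives $\sum_ja_jS(A|X_j\setminus A)\le S(A)+Cs$. The lemma follows from strong subadditivity and $\sum a_j=2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:subvolume}]
Let $M=2br_0+3$. Cut a rectangle with sides at most $Ms$ along a grid of mesh $s$ that starts at one of its corners. If there are fewer than $M^2$ pieces, its entropy is at most $(M^2-1)S_\square(s)$. Otherwise the central piece is a square $A$ of side $s$, and the rectangle contains $A^{+br_0s}$. We then condition $A$ on the other pieces and use Lemma~\ref{lem:buffer}. In both cases the entropy is at most $(M^2-\frac12)S_\square(s)+Cs$, so
\[
S_\square(Ms)\le(M^2-\tfrac12)\,S_\square(s)+Cs .
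\]
Iteration gives the claim, with $\gamma_0$ defined by $M^{2-\gamma_0}=M^2-\frac12$.
\end{proof}

\end{document}
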